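\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{result}{Result}
\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\acc}{\mathsf{acc}}
\newcommand{\GCC}{\mathbf{GCC}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}

\title{Gap Cycle Counting Without the Noise:\\
Tight Factorial Lower Bounds in Random Order Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In gap cycle counting, a stream presents an $n$-vertex graph that is a disjoint union of $k$-cycles or of $2k$-cycles, and the task is to tell which. For uniformly random edge order, Assadi and Sundaresan [STOC 2023] proved a one-pass lower bound for a noisy version of the problem when $k\ge1600\ln n$.

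We prove a lower bound for \textbf{every cycle length}, with \textbf{no noise}, and for \textbf{multiple passes}. For $p$ up to about $\log(n/k)/\log\log(n/k)$, any $p$-pass algorithm needs $\Omega(k/p)^k$ bits of space, until this quantity reaches $(n/k)^{\Omega(1)}$. A simple algorithm uses $O(k/p)^k$ words. For longer cycles the lower bound rises to $(n/k)^{1-o(1)}$.

We also show that estimating the number of connected components to within $\eps n$ in one pass over a random order stream needs $\min\{(1/\eps)^{\Omega(1/\eps)}\log n,\;n^{\Omega(1)}\}$ bits. This matches the algorithm of Chiplunkar, Kallaugher, Kapralov, and Price [FOCS 2022], including the factor $\log n$. It establishes the conjecture of Peng and Sohler [SODA 2018] for all small $\eps$, constant values included.
\end{abstract}

\section{Introduction}

Many graph parameters that are hard to estimate in a stream become tractable when the edges arrive in random order~\cite{MMPS17,PS18}. The usual reason is local exploration. A component of size $k$ arrives in a convenient order with probability $k^{-O(k)}$, so an algorithm that explores from $k^{O(k)}$ vertices will collect some such components in full. In this way Peng and Sohler~\cite{PS18} estimated the number of connected components to within $\eps n$, and Chiplunkar, Kallaugher, Kapralov, and Price~\cite{CKKP22} reduced the space to $(1/\eps)^{O(1/\eps)}\log n$ bits.

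Peng and Sohler conjectured that space exponential in $1/\eps$ is necessary. Two lower bounds address this conjecture. The first, in~\cite{CKKP22}, has the right factorial form. However, it concerns \emph{finding} a small component, and it needs a stream in which edges arrive in correlated pairs. The second, by Assadi and Sundaresan~\cite{AS23}, concerns estimation in a truly random order. It gives $2^{\Omega(1/\eps)}$, but only for $\eps=O(1/\log n)$, and they ask for an extension to the whole range of $\eps$. Voronova~\cite{Vor26} recently extended their bound to quantum memory, in the same range.

We determine the space complexity of this estimation problem, up to the constant in the exponent, whenever it is below a fixed power of $n$.

\subsection{Gap Cycle Counting in Random Order Streams}

The following problem of Verbin and Yu~\cite{VY11} isolates the cost of local exploration.

\begin{problem}[\textbf{Gap Cycle Counting}]
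Let $2k$ divide $n$. In $\GCC_{n,k}$, the input graph consists either of $n/k$ disjoint $k$-cycles or of $n/2k$ disjoint $2k$-cycles. The goal is to decide which, with probability at least $2/3$.
\end{problem}

In adversarial order, lower bounds are known for one pass~\cite{VY11} and for several passes~\cite{AKSY20,AN21}. For random order, the main theorem of~\cite{AS23} treats the \emph{noisy} version, in which half of the vertices lie on disjoint paths. It shows that for $k\ge1600\ln n$, one-way communication $\Omega(n)$ is needed when the edges are split at random between two players. This route cannot reach short cycles: when $k$ is well below $\log n$, one of the players sees a whole cycle. We work with the stream itself.

\begin{result}\label{res:gcc}
Let $m=n/k$ and let $p\log(2p)$ be at most a small constant times $\log m$. Any $p$-pass algorithm for $\GCC_{n,k}$ in random order streams needs $\min\{\Omega(k/p)^k,\ m^{\Omega(1)}\}$ bits. For each fixed $\delta>0$, it also needs $\min\{\Omega(k/p)^{\Omega(k)},\ m^{1-\delta}\}$ bits.
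\end{result}

The first bound is tight up to the constant in the base and the word size, since $O(k/p)^k\log n$ bits suffice (Proposition~\ref{prop:upper}). For one pass, the second bound reaches $m^{1-\delta}$ already at $k=O_\delta(\log n/\log\log n)$. Both bounds carry over to the noisy problem, because an algorithm can insert the paths itself. We know of no earlier multi-pass lower bound for either problem in random order.

\subsection{Random Order Streaming Lower Bounds for Estimation Problems}

\begin{result}\label{res:cc}
In random order streams, one-pass algorithms need $\min\{(1/\eps)^{\Omega(1/\eps)}\log n,\ n^{\Omega(1)}\}$ bits to estimate any of the following to within $\eps n$, even in graphs of maximum degree two:
\begin{enumerate}[label=$(\roman*)$,nosep]
\item the number of connected components;
\item the size of a maximum matching;
\item the size of a maximum independent set.
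\end{enumerate}
With $p$ passes, the base $1/\eps$ becomes $\Omega(1/(\eps p))$.
\end{result}

Theorem~\ref{thm:cc} gives the precise ranges. The factor $\log n$ makes the bound meaningful for constant $\eps$, where a bound depending on $\eps$ alone would be smaller than the cost of storing one edge.

Three gaps remain. For $\GCC$ itself, our upper and lower bounds differ by a factor $\log n$. For $k\ge1600\ln n$, one pass, and the noisy problem, the $\Omega(n)$ bound of~\cite{AS23} is larger than our $m^{1-\delta}$. Finally, we assume that all passes see the same order. We have not optimized any constants.

\subsection{Our Techniques}

As in~\cite{AKSY20,AN21,AS23}, a hybrid argument changes one cycle at a time. The cycle is hidden among $M$ paths routed through random matchings, and we must bound an advantage of order $1/M$. The proof has three further steps.

\emph{From deciding to searching.} We cut the stream into many blocks and give each block to a player. A player \emph{exposes} an edge when its messages have made that edge too likely. This is the density-restoring partition of G\"o\"os, Pitassi, and Watson~\cite{GPW17}, which was applied to pointer chasing in~\cite{MYZ25} and to multi-pass streaming in~\cite{FMW25}. By expanding a product of permutation matrices, we show that the advantage is controlled by the number of long exposed paths.

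\emph{Counting exposed paths.} A long exposed path almost always grows outward from a single seed. This requires a favorable arrival order, which has probability $O(p/k)^k$. The picture of seeds is from~\cite{CKKP22}, where it is analyzed by Fourier methods for one pass. With many players there are too many possible seeds, so we use the fact that a streaming algorithm forgets. A growing path must carry a fresh random vertex from one block to a later one, and $s$ bits can carry only $O(s/\log M)$ such vertices at a time.

\emph{Creating the noise.} The hybrid argument needs some randomly routed paths to start from, and a noise-free instance has none. We obtain them by folding cycles in half, so that both halves follow the same random route and the cycle length does not depend on that route. The idea of hiding noise inside legal cycles appears in~\cite{AKSY20}, and our folding is related to the use of a permutation followed by its inverse in~\cite{AS23}.

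\section{Preliminaries}

\paragraph{Notation.} Logarithms are in base two, $[m]=\{1,\dots,m\}$, $x_+=\max\{x,0\}$, and $x_-=\max\{-x,0\}$. For a matrix $Y$, we write $|Y|$ for its entrywise absolute value and $\|Y\|_1$ for the sum of the entries of $|Y|$. Inequalities between matrices are entrywise.

\paragraph{The model.} An algorithm with space $s\ge1$ has a state in $\{0,1\}^s$. Each update may depend on the state, the current edge, the pass, the position in the stream, and a random string that is not charged to the space. The output is determined by the final state and the random string. We generate the random order by giving the edges independent uniform \emph{timestamps} in $[0,1)$.

An algorithm can rename the vertices at random for free. We may therefore assume that its acceptance probability depends only on the isomorphism class of the timestamped graph.

\begin{fact}\label{fact:jensen}
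For a random variable $X$ and an event $\cE$, we have $\E[X\mid\cE]\le\ln\E[e^X]+\ln(1/\Pr[\cE])$.
\end{fact}
This follows from Jensen's inequality and $\E[e^X\mid\cE]\le\E[e^X]/\Pr[\cE]$.

\section{A Random Order Lower Bound for Gap Cycle Counting}

The following theorem formalizes Result~\ref{res:gcc}.

\begin{theorem}\label{thm:gcc}
There is a constant $c>0$, and for each $\delta\in(0,1)$ a constant $c_\delta>0$, with the following property. Suppose a $p$-pass algorithm with space $s$ solves $\GCC_{n,k}$ in random order streams, and let $m=n/k$.
\begin{enumerate}[label=$(\roman*)$]
\item If $p\log(2p)\le c\log m$, then $s\ge\min\{(ck/p)^k,\ m^c\}$.
\item If $p\log(2p)\le c_\delta\log m$, then $s\ge\min\{(c_\delta k/p)^{c_\delta k},\ m^{1-\delta}\}$.
\end{enumerate}
\end{theorem}

In this section we reduce the theorem to a lemma about an intermediate problem. That lemma is proved in Section~\ref{sec:closing}.

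\subsection{Building Blocks}

A \emph{row} is a path with $k$ edges. Given $m$ rows and a permutation $\gamma$ of $[m]$, form the graph $G(\gamma)$ by identifying the last vertex of row $j$ with the first vertex of row $\gamma(j)$. It has $km$ vertices, and each cycle of $\gamma$ of length $\alpha$ becomes a cycle of length $\alpha k$. The two cases of $\GCC$ arise when $\gamma$ is the identity and when $\gamma$ is an involution without fixed points.

We write $\acc(\gamma)$ for the probability that the algorithm accepts $G(\gamma)$. Our plan is to show that in both cases $\acc(\gamma)$ is close to its average over a uniformly random permutation.

\subsection{The Path Closing Problem}

\begin{problem}[\textbf{Path Closing}]
Let $V_0,\dots,V_\ell$ be disjoint sets of size $M$, and let $\pi_i:V_{i-1}\to V_i$ be independent uniform bijections. Put $\pi=\pi_\ell\circ\dots\circ\pi_1$, and fix a bijection $\rho:V_0\to V_\ell$. There are two versions.
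\begin{itemize}
\item \textbf{Stream version.} The edges $(x,\pi_i(x))$ receive independent uniform timestamps. They are merged with any fixed set of other edges having fixed timestamps, and read by a $p$-pass algorithm with space $s$.
\item \textbf{Alternating version.} Here $\ell$ is even and player $i$ holds $\pi_i$. In each of $p$ passes, the players speak in the order $1,3,\dots,\ell-1,2,4,\dots,\ell$, and each writes $s$ bits on a blackboard. The last message determines the output.
\end{itemize}
For $u\in V_0$, let $d(u)=\big|\Pr[\text{accept}]-\Pr[\text{accept}\mid\pi(u)=\rho(u)]\big|$. The \textbf{total advantage} is $\eta=\sum_ud(u)$.
\end{problem}

\begin{lemma}\label{lem:closing}
There are constants $c_1,C_1>0$, and for each $\delta\in(0,1)$ constants $c_2,C_2>0$, such that the following hold.
\begin{enumerate}[label=$(\alph*)$]
\item In the stream version, if $C_1p\le\ell\le c_1\log M$ and $s\le M^{c_1}$, then
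\[
\eta\le\frac{s}{\log M}\Big(\frac{C_1p}{\ell}\Big)^{\ell}+M^{-c_1}.
\]
\item In the stream version, if $s\le M^{1-\delta}$, $\ell\le c_2\log M$, and $(\ell/(C_2p))^{\ell/C_2}\ge M$, then $\eta\le M^{-1/2}$.
\item In the alternating version, if $s\le M^{1-\delta}$, $\ell=16\lceil8/\delta\rceil^2p$, and $p\log(2p)\le c_2\log M$, then $\eta\le M^{-3/2}$.
\end{enumerate}
\end{lemma}

The stream version drives the hybrid argument. In the next lemma, the last $\ell<k$ edges of each row have independent uniform timestamps. The other timestamps may follow any distribution that is independent of these and of $\gamma$.

\begin{lemma}\label{lem:hybrid}
Let $\rho$ be a permutation of $[m]$ and $R\subseteq[m]$. Let $\gamma$ be a uniform permutation, and let $\gamma_R$ be uniform among those that agree with $\rho$ outside $R$. Suppose $\eta^*$ bounds the total advantage in the stream version for all $|R|\le M\le m$. Then
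\[
|\E\,\acc(\gamma_R)-\E\,\acc(\gamma)|\le(1+\ln m)\,\eta^*.
\]
If instead $R$ is a uniformly random set of size $\lceil m/2\rceil$, the bound is $\eta^*$.
\end{lemma}

\begin{proof}
Impose the conditions $\gamma(u)=\rho(u)$ one at a time. Suppose they have been imposed for $u\in I$, and let $M=m-|I|$. Let $V_0$ consist of the vertices at distance $\ell$ from the end of the rows outside $I$. Let $V_\ell$ consist of the first vertices of the rows outside $\rho(I)$.

Up to the names of the vertices in between, the last $\ell$ edges of the rows outside $I$ form an instance of Path Closing. Fix the timestamps of all other edges, and average over them afterwards. Imposing the condition for $u$ changes the acceptance probability by at most $d(u)$.

Choose $u$ uniformly among the $M-|R|$ rows outside $I\cup R$. The average change is at most $\eta^*/(M-|R|)$, and summing over $M$ gives the first bound. For the second, choose $u$ uniformly among all $M$ rows outside $I$, and use $\sum_{\lceil m/2\rceil<M\le m}1/M\le1$.
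\end{proof}

\subsection{Creating the Noise}

It remains to compare $\rho$ with $\gamma_R$ for some large set $R$. Let $L$ be even, with $2L<k$. Cut $[0,1)$ into $L$ equal \emph{windows}, labeled from left to right by $1,3,\dots,L-1,2,4,\dots,L$. We describe paths by the distribution of their timestamps, which are always independent:
\begin{itemize}[nosep]
\item type $S$ has $L$ edges, the $i$-th uniform in window $i$;
\item type $S^{-1}$ is the reverse of $S$, and $Q=SS^{-1}$;
\item type $\Phi$ has $k-2L$ edges, each uniform in $[0,1)$.
\end{itemize}
Both $Q$ and $\Phi$ are invariant under reversal.

A row is \emph{special} if its first $2L$ edges fall in the windows prescribed by $Q$. Rows are special independently, with probability $L^{-2L}$. Condition on the set of special rows and on the first $2L$ timestamps of every other row. Until the end of this section, $\acc$ refers to this conditional distribution, in which each special row has type $Q\Phi$.

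\begin{lemma}\label{lem:noise}
Suppose the total advantage in the alternating version with $L$ players and layers of size $M$ is always at most $M^{-3/2}$. Let all cycles of $\rho$ have the same length $\nu\in\{1,2\}$. Let $R,R'$ be disjoint sets of special rows, each a union of $M-1$ cycles of $\rho$. Then $|\acc(\gamma)-\acc(\rho)|\le16M^{-1/2}$ for every $\gamma$ that agrees with $\rho$ outside $R$.
\end{lemma}

\begin{proof}
For such $\gamma$, the value $\acc(\gamma)$ depends only on the cycle type of $\gamma$ on $R$. Any two cycle types are connected by at most $2|R|\le4M$ merges and splits. So it suffices to show that merging two cycles in $R$, of lengths $\alpha$ and $\beta$, changes $\acc$ by at most $4M^{-3/2}$.

Take an instance of the alternating version, and fix $u\in V_0$ and $w\in V_L$. Replace those two cycles and the rows of $R'$ by the following graph.
\begin{enumerate}[label=$(\roman*)$]
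\item Create two vertices $a_x,b_x$ for each $x$ in each layer. Identify $a_y$ with $b_y$ for $y\in V_L\setminus\{w\}$.
\item Whenever $\pi_i(x)=y$, add the edges $a_xa_y$ and $b_xb_y$, with uniform timestamps in window $i$.
\item For $x\in V_0\setminus\{u\}$, join $a_x$ to $b_x$ by a path of type $\Phi(Q\Phi)^{\nu-1}$.
\item Start a path of type $S^{-1}\Phi(Q\Phi)^{\alpha-1}$ at $a_w$, and one of type $S^{-1}\Phi(Q\Phi)^{\beta-1}$ at $b_w$. In the \emph{parallel} variant they end at $a_u$ and $b_u$ respectively. In the \emph{crossed} variant they end at $b_u$ and $a_u$.
\end{enumerate}
Use public randomness for all timestamps, attaching those in $(ii)$ to $a_x$ and $b_x$. Player $i$ then knows all edges in window $i$, so the players can simulate the algorithm.

If $\pi(u)=w$, each $x\ne u$ yields a cycle of $\nu$ special rows. The remaining edges form two cycles of $\alpha$ and $\beta$ special rows in the parallel variant, and one cycle of $\alpha+\beta$ special rows in the crossed variant. These are the two distributions that we want to compare.

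If $\pi(u)\ne w$, there are $M-2$ cycles of $\nu$ special rows. Moreover, $a_u$ is joined to $b_u$ by a path of type $Q$, and $a_w$ is joined to $b_w$ by a path of type $S^{-1}\Phi(Q\Phi)^{\nu-1}S$. In \emph{both} variants, these paths and those of $(iv)$ form one cycle of $\alpha+\beta+\nu$ special rows.

In each variant, the acceptance probabilities given $\pi(u)=w$ and given $\pi(u)\ne w$ differ by at most $M^{-3/2}/(1-1/M)\le2M^{-3/2}$. The latter probability is the same in both variants, which completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gcc}}

Fix $\delta'\in(0,1/2]$, and suppose that $s\le m^{(1-\delta')^2}$. Set $L=16\lceil8/\delta'\rceil^2p$ and $M_0=\lfloor L^{-4L}m/8\rfloor+1$. If $p\log(2p)/\log m$ is small enough in terms of $\delta'$, then $M_0-1\ge m^{1-\delta'}$, and Lemma~\ref{lem:closing}$(c)$ applies to $M_0$ and $\delta'$. We may assume that $k/p$ is at least a large constant, since otherwise the claimed bounds are below $1$. In particular, $k\ge4L$.

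Let $\rho$ be the identity or an involution without fixed points. By a Chernoff bound, with probability $1-o(1)$ at least $2(M_0-1)$ cycles of $\rho$ consist of special rows. Choose $R,R'$ from these cycles. Apply Lemma~\ref{lem:noise}, and then Lemma~\ref{lem:hybrid} with any $\ell\le k-2L$. Doing this for both choices of $\rho$ and averaging over the conditioning gives
\begin{equation}\label{eq:gap}
\tfrac13\le2(1+\ln m)\,\eta^*+o(1),
\end{equation}
where $\eta^*$ bounds the total advantage in the stream version for $m^{1-\delta'}\le M\le m$.

For $(i)$, suppose $s\le m^c$. Take $\delta'=1/2$ and $\ell=\min\{k-2L,\lfloor(c_1/2)\log m\rfloor\}$. Lemma~\ref{lem:closing}$(a)$ and~\eqref{eq:gap} give $s=\Omega\big((\ell/(C_1p))^\ell\big)$. If $\ell=k-2L$, this is at least $(ck/p)^k$, because $(k/p)^{2L}=e^{O(k)}$. Otherwise it exceeds $m$, because $p\le c\log m$, and we have a contradiction.

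For $(ii)$, suppose $s\le m^{1-\delta}$. Take $\delta'=\delta/2$, with the corresponding constants $c_2,C_2$. If $(k/(2C_2p))^{k/(2C_2)}\ge m$, then $\ell=\min\{k-2L,\lfloor(c_2/2)\log m\rfloor\}$ satisfies the conditions of Lemma~\ref{lem:closing}$(b)$, which contradicts~\eqref{eq:gap}. Otherwise $m^c>(k/(2C_2p))^{ck/(2C_2)}$, and $(i)$ gives $s\ge(c_\delta k/p)^{c_\delta k}$. \qed

\section{A Lower Bound for Path Closing}\label{sec:closing}

This section proves Lemma~\ref{lem:closing}. Its hypotheses force $M$ to be large. Since $\eta$ is convex in the algorithm, we assume that the algorithm is deterministic. We identify $V_\ell$ with $V_0$ through $\rho$, so layers are indexed cyclically. Edges are directed from $V_{i-1}$ (the tail) to $V_i$ (the head), and all paths are directed.

\subsection{Boards and Exposed Edges}

In the stream version, cut $[0,1)$ into $T$ equal \emph{blocks}, where $T$ is chosen later. Let $U_{i,t}$ and $W_{i,t}$ be the sets of tails and heads of the edges of $\pi_i$ in block $t$. The \emph{board} consists of these sets and the timestamp of the edge leaving each vertex. Given the board, the restrictions $\pi_{i,t}:U_{i,t}\to W_{i,t}$ are independent uniform bijections. Player $t$ holds $\pi_{1,t},\dots,\pi_{\ell,t}$. The players simulate the algorithm, each writing the state at the end of its block on a blackboard.

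In the alternating version, set $T=1$, $U_{i,1}=V_{i-1}$, and $W_{i,1}=V_i$. In both versions, a \emph{time} is a pair $(r,t)$, meaning the $t$-th turn of pass $r$. Define
\[
b=p(s+10\log M),\qquad K=Tb,\qquad \sigma=\frac{25T^6b\log M}{M},\qquad\theta=\frac{T\log M}{\sqrt M}.
\]
Put $\kappa=\ell/T$ in the stream version and $\kappa=0$ in the alternating version. Our parameters will always satisfy $\sigma\le1/100$ and $\kappa\le1$, with at most $M$ turns in total. Note that $\theta\le\sqrt\sigma/5$ and $T^2K/M\le\sigma$.

A board is \emph{good} if $|W_{i,t}\cap U_{i+1,t'}|=(1\pm\theta)M/T^2$ for all $i,t,t'$. Then also $|U_{i,t}|=(1\pm\theta)M/T$. Each intersection has size distributed as $\mathrm{Bin}(M,T^{-2})$. By a Chernoff bound, the board is good except with probability $M^{-5}$.

For a potential edge $e\in U_{i,t}\times W_{i,t}$, let $q(e)=1/|U_{i,t}|$, and let $q(E)=\prod_{e\in E}q(e)$. Let $A_i$ and $A_{i,t}$ be the $V_{i-1}\times V_i$ adjacency matrices of $\pi_i$ and $\pi_{i,t}$. Let $B_{i,t}$ have entry $q(e)$ on $U_{i,t}\times W_{i,t}$ and zero elsewhere, and put $B_i=\sum_tB_{i,t}$. Let $J$ have all entries $1/M$. The matrices $A_i$ and $B_i$ are doubly stochastic. On a good board, each entry of $B_iB_{i+1}$ has the form $|W_{i,t}\cap U_{i+1,t'}|/(|U_{i,t}||U_{i+1,t'}|)$, so
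\begin{equation}\label{eq:BB}
|(B_i-J)(B_{i+1}-J)|=|B_iB_{i+1}-J|\le4\theta J.
\end{equation}

\paragraph{Exposing edges.} We refine the protocol as in~\cite{GPW17}. Each player has a set $\cX$ of inputs consistent with the transcript, and a set $F$ of \emph{exposed} edges present in all of them. Initially $F$ is empty. At its turn, the player does the following, breaking ties by a fixed rule.
\begin{enumerate}[label=$(\roman*)$]
\item It sends its message, which restricts $\cX$ to $\cX'$. If $|\cX'|<2^{-s}M^{-5}|\cX|$, it \emph{fails}.
\item It divides $\cX'$ into parts. While the set $\cX''$ of unassigned inputs has size at least $M^{-5}|\cX'|$, it takes a maximal set $E$ of its potential edges, disjoint from $F$, that is present in at least a $6^{|E|}q(E)$ fraction of $\cX''$. (The empty set qualifies.) The inputs in $\cX''$ containing $E$ form a new part.
\item It announces the part containing its input and adds that part's set $E$ to $F$. If its input is in no part, it fails.
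\end{enumerate}
A player that fails announces this, and afterwards sends only its ordinary messages. From now on, ``transcript'' means this refined transcript. Given the board and the transcript up to any time, the inputs are independent and uniform on their sets $\cX$. Each turn fails with probability at most $2M^{-5}$.

\begin{lemma}\label{lem:expose}
Each player exposes at most $b$ edges, whatever messages it receives. Given the board and the transcript up to any time, a player that has not failed satisfies:
\begin{enumerate}[label=$(\roman*)$]
\item every set $E$ of its unexposed potential edges is present with probability at most $6^{|E|}q(E)$;
\item $\|\E[A_{i,t}]-B_{i,t}\|_1\le4\sqrt{Mb\log M}$ for each bijection $\pi_{i,t}$ that it holds.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu$ be the uniform measure on the player's inputs. Since $w(w-1)\cdots(w-j+1)\ge(w/e)^j$, a set $E$ is present under $\mu$ with probability at most $e^{|E|}q(E)$. This gives $(i)$ initially. After a turn, $(i)$ follows from the maximality of the set that was exposed.

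A turn that exposes $E$ multiplies $\mu(\cX)$ by at least $2^{-s}M^{-10}6^{|E|}q(E)$. Hence, until failure,
\[
2^{-b}6^{|F|}q(F)\le\mu(\cX)\le e^{|F|}q(F).
\]
It follows that $|F|\le b$ and $\ln(1/\mu(\cX))\le2b\log M$.

For $(ii)$, fix a sign matrix, and let $X$ be its entrywise inner product with $A_{i,t}-B_{i,t}$. A transposition changes $X$ by at most $4$. Hoeffding's lemma, applied to the Doob martingale, gives $\E_\mu e^{\lambda X}\le e^{2\lambda^2M}$. Apply Fact~\ref{fact:jensen} to $\lambda X$ and optimize $\lambda$. This yields $\E[X\mid\cX]\le\sqrt{8M\ln(1/\mu(\cX))}$ for every sign matrix, as required.
\end{proof}

In particular, each layer has at most $K$ exposed edges. In the stream version, the whole graph has at most $K$.

We will bound traces using the following claim. Call $B_{i,t}$ and $J$ \emph{flat}, with weights $1/T$ and $1$ respectively.

\begin{claim}\label{clm:chain}
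Fix a good board. Consider a product of nonnegative matrices along consecutive layers. Suppose some factors are flat, and the rest, called irregular, are pairwise non-adjacent in the cyclic order. Then the trace is at most
\[
\prod_{\text{flat }P}\big(2\cdot\mathrm{weight}(P)\big)\prod_{\text{irregular }Y}\frac{T^2\|Y\|_1}{M}.
\]
\end{claim}

\begin{proof}
Each flat matrix has the form $\mathbf1_U\mathbf1_W^{\top}/|U|$. So the trace is a product of scalars $\mathbf1_W^\top Y\mathbf1_{U'}/|U|$, one for each cyclically consecutive pair $P,P'$ of flat factors. Here $Y$ is the irregular factor between them, or the identity if there is none. For the identity, goodness bounds the scalar by $2\cdot\mathrm{weight}(P')$. Otherwise the scalar is at most $2T\|Y\|_1/M\le2\cdot\mathrm{weight}(P')\,T^2\|Y\|_1/M$.
\end{proof}

\subsection{From Distinguishing to Exposing}

For $1\le a<\ell$, let $N_a$ be the number of paths of $a$ edges that are entirely exposed at the end of the protocol. Put $\xi=\max\{\sigma,\kappa\}^{1/4}$.

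\begin{lemma}\label{lem:search}
For every $1\le a<\ell$,
\[
\eta\le3^\ell\,\E[N_a]+2^{7\ell}M\max_{f\ge0}\Big(\sigma^f\,\xi^{(\ell-3-f(a+2))_+/4}\Big)+M^{-2}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal G$ denote the board and the final transcript. Conditioning on $\pi(u)=u$ multiplies the law of $\mathcal G$ by the density $M\Pr[\pi(u)=u\mid\mathcal G]$. Therefore
\[
d(u)\le\E\big(1-M\Pr[\pi(u)=u\mid\mathcal G]\big)_+ .
\]
Bad boards and failures contribute at most $M^{-2}$ to $\eta$. Fix any other value of $\mathcal G$, and take all expectations conditional on it. Since $\prod_iA_i-J=\prod_i(A_i-J)$, we need to bound
\begin{equation}\label{eq:neg}
M\sum_u\Big(\E\Big[\prod_i(A_i-J)\Big][u,u]\Big)_-.
\end{equation}

Write $A_i=F_i+H_i$, where $F_i$ holds the exposed edges, and put $X_i=H_i-J$. Expand $\prod_i(F_i+X_i)$ into $2^\ell$ \emph{words}. An \emph{$F$-run} of a word is a maximal cyclic interval of $F$'s.

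\paragraph{Words with an $F$-run of length at least $a$.} Expand each $X_i$ as $H_i-J$. This gives at most $3^\ell$ terms over all these words. A term with no factor $J$ is nonnegative. A term with a factor $J$ is, up to sign, a product of nonnegative matrices whose row and column sums are at most $1$. Rotating $J$ to the front shows that the trace of this product is at most $N_a/M$. These words therefore contribute at most $3^\ell N_a$ to~\eqref{eq:neg}.

\paragraph{The other words.} Fix a word with $f$ $F$-runs, all shorter than $a$. It has at least $\ell-f(a-1)$ positions of type $X$, and they form at most $f+1$ intervals of $[\ell]$. So we can choose $g\ge(\ell-3-f(a+2))_+/4$ disjoint quadruples of consecutive $X$-positions in $[\ell]$. Write
\[
X_i=\sum_tD_{i,t}+\bar B_i,\qquad D_{i,t}=H_{i,t}-B_{i,t},\qquad\bar B_i=B_i-J,
\]
where $H_{i,t}$ is the unexposed part of $A_{i,t}$. Label each $X$-position by $D$ or $\bar B$, in one of at most $2^\ell$ ways.

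If both middle positions of a quadruple have label $\bar B$, their product is bounded by~\eqref{eq:BB}. In every other quadruple, \emph{mark} one middle position with label $D$. Let $h$ be the number of marks. Now choose an index $t_i\in[T]$ for each $D$-position. Call a mark \emph{alone} if its bijection $\pi_{i,t_i}$ is held by a player who holds the bijection of no other $D$-position.

Use the independence of the players and Lemma~\ref{lem:expose}$(i)$. The absolute value of the expected product is at most the product obtained by these replacements:
\begin{itemize}[nosep]
\item a mark that is alone becomes $|\E D_{i,t_i}|$;
\item every other $D$-position becomes $7B_{i,t_i}$;
\item a middle pair of $\bar B$'s becomes $4\theta J$, and every other $\bar B_i$ becomes $\sum_tB_{i,t}+J$.
\end{itemize}
By Lemma~\ref{lem:expose}, $\|\E D_{i,t}\|_1\le4\sqrt{Mb\log M}+b\le\sqrt\sigma M/T^3$.

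Apply Claim~\ref{clm:chain}, taking the $F$-runs and the marks that are alone as the irregular factors. These are non-adjacent, because marks lie in the middle of quadruples. The factors contribute at most the following:
\begin{center}
\begin{tabular}{c|c|c|c|c}
$F$-run & mark that is alone & other $D$ & middle pair of $\bar B$'s & other $\bar B$\\\hline
$\sigma$ & $\sqrt\sigma/T$ & $14/T$ & $2\xi$ & $4$
\end{tabular}
\end{center}
Summing over the $t_i$ gives at most $14^\ell\sigma^f\xi^{g-h}\,\E_{t}[\sigma^{h'/2}]$. Here $h'$ counts the marks that are alone, and the $t_i$ are independent and uniform.

In the alternating version $h'=h$. In the stream version, reveal the unmarked $t_i$ first and then the marked ones. If $h'\le h/2$, at least $h/4$ marks repeat an earlier value, which has probability at most $2^h\kappa^{h/4}$. In both versions,
\[
\E_t[\sigma^{h'/2}]\le\sigma^{h/4}+2^h\kappa^{h/4}\le2^\ell\xi^h.
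\]
Summing over labelings and words, these words contribute at most $112^\ell M\max(\sigma^f\xi^g)$ to~\eqref{eq:neg}.
\end{proof}

\subsection{Exposed Paths with Many Valleys}

For an exposed path, let $\tau=(\tau_1,\dots,\tau_a)$ list the times at which its edges were exposed. A \emph{valley} is a maximal interval on which $\tau$ is constant and whose neighboring positions, where they exist, have later times. The positions outside the valleys can be divided into two \emph{slopes} per valley, possibly empty. Along each slope, $\tau$ weakly increases away from the valley.

\begin{lemma}\label{lem:valley}
Fix a good board, a starting layer, and a vector $\tau$ with $v$ valleys and $a'$ positions outside them. The expected number of paths exposed at exactly these times is at most $2M(12/T)^{a'}(T^2K/M)^v$.
\end{lemma}

\begin{proof}
The number of such paths is $M\Tr(J\prod_iF_i^{\tau_i})$, where $F_i^{\zeta}$ holds the edges of the $i$-th layer of the path exposed at time $\zeta$. We process the times $\zeta$ from last to first. At each step we replace the factors with time $\zeta$ by deterministic matrices, without decreasing the expected trace.

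First consider a valley with time $\zeta$, and let $Y$ be its product. Its two neighbors are already multiples of flat matrices. So the trace depends on $Y$ only through a scalar $\mathbf1_W^\top Y\mathbf1_{U'}\le K$. Replace $Y$ by a fixed nonnegative matrix of total mass $K$ supported on $W\times U'$.

Next, condition on the transcript before $\zeta$, which determines all factors with earlier times. Edges exposed at time $\zeta$ are present and were unexposed before, and their player had not failed. By Lemma~\ref{lem:expose}$(i)$, we can replace the remaining factors with time $\zeta$ by the corresponding matrices $6B_{i,t}$.

When all times have been processed, Claim~\ref{clm:chain} gives the bound.
\end{proof}

Consider the stream version with $T\ge24$. A vector $\tau$ is determined by the length, the time, and the two slopes of each valley. The sum of $(12/T)^j$ over all weakly increasing sequences of times, of all lengths $j$, equals $(1-12/T)^{-pT}\le e^{24p}$. Put $\sigma'=\ell pe^{48p}\sigma$. If $\sigma'\le1/2$, then on every good board,
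\begin{equation}\label{eq:many}
\E[\text{number of exposed $a$-edge paths with at least $v$ valleys}]\le4\ell M(\sigma')^v.
\end{equation}

\subsection{Exposed Paths with One Valley}\label{sec:one}

In this subsection we assume the hypotheses of Lemma~\ref{lem:closing}$(a)$, and set
\[
T=\lceil M^{1/100}\rceil,\qquad a=\ell-4005,\qquad\beta=201.
\]
For small $c_1$, we have $b\le M^{1/100}$ and $K\le2M^{1/50}$. The bound of Lemma~\ref{lem:valley} loses powers of $T$, which we cannot afford for paths with one valley. This is where we use that each player sees only the current state of the algorithm.

Let $\cY_{r,t}$ be the set of last vertices of paths with the following properties:
\begin{itemize}[nosep]
\item the path has between $2$ and $\beta$ edges, all exposed in pass $r$;
\item its first edge lies in a block $t_1$ and all its other edges lie in one block $t_2$, with $t_1<t_2<t$.
\end{itemize}
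A vertex $y\in\cY_{r,t}$ is a \emph{forward relay at $(r,t)$} if the edge leaving $y$ is exposed at time $(r,t)$. Backward relays are defined in the same way with all edges reversed. Put $\Delta_t=T-t+1$.

\begin{lemma}\label{lem:relay}
$\displaystyle\sum_{r,t}\frac{\Delta_t}{T}\,\E[\text{number of forward relays at }(r,t)]\le\frac{20p^2s}{\log M}+M^{-1/10}$. The same bound holds for backward relays.
\end{lemma}

\begin{proof}
We treat forward relays. The backward case is identical with heads and tails exchanged.

Fix $(r,t)$, and write $\cY=\cY_{r,t}$ and $\Delta=\Delta_t$. The \emph{past} consists of the edges and timestamps in blocks before $t$, and the \emph{future} consists of the rest. The \emph{past board} is the part of the board concerning the past. Let $g=(g_1,\dots,g_r)$ be the states at the start of the first $r$ passes. Let $z=(z_1,\dots,z_r)$ be the states entering block $t$ in these passes.

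The exposures of a player depend only on its own block, the states it has received, and its position in the stream. Hence $\cH=(\text{past},g)$ determines both $z$ and $\cY$.

Given the past, the law of the future depends only on the past board. Conditioning also on $g$ imposes the event $\cE$ that, for each $r'<r$, the future takes the state $z_{r'}$ to $g_{r'+1}$. Define
\begin{align*}
\cZ&=\{y:\Pr[\text{the edge leaving $y$ is exposed at }(r,t)\mid\cH]>M^{-1/2}\},\\
\cP&=\{y:\Pr[\text{the edge leaving $y$ lies in block }t\mid\cH]>2/\Delta\}.
\end{align*}
Then $\cZ$ is a function of the past board, $g$, and $z$, and $|\cZ|\le b\sqrt M$. The set $\cP$ is a function of the past board, $g$, and $z_1,\dots,z_{r-1}$. So $\cP$ is determined by the board and the transcript of the first $r-1$ passes. Since $|\cY|\le K$,
\begin{equation}\label{eq:relay}
\E[\text{number of forward relays at }(r,t)]\le KM^{-1/2}+\frac2\Delta\,\E|\cY\cap\cZ|+\E|\cY\cap\cP|.
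\end{equation}
Bad boards contribute at most $KM^{-5}$ to each expectation on the right.

\paragraph{Bounding $\cY\cap\cZ$.} Fix a good board and \emph{arbitrary} values of $g$ and $z$. This fixes a set $\cZ(g,z)$, which we take to be empty if the values cannot occur. Let $\cY(g)$ be the set obtained by running the $r$ passes over the past from the states $g$.

Reveal the bijections of the past block by block. In block $t_2$, start from each head of an edge exposed in an earlier block in this run. Follow up to $\beta-1$ edges inside block $t_2$, and only then reveal the rest of the block. At most $\beta K$ edges are followed in total, and their heads include $\cY(g)$. Each newly revealed head is uniform among at least $M/(4T)$ vertices. Thus for $j\ge1$,
\[
\Pr\big[|\cY(g)\cap\cZ(g,z)|\ge j\big]\le\Big(\beta K\cdot\frac{4Tb\sqrt M}{M}\Big)^j\le M^{-0.4j}.
\]
Take a union bound over the at most $2^{2ps}$ values of $(g,z)$. For $j>10ps/\log M$, we get $\Pr[|\cY\cap\cZ|\ge j]\le M^{-0.2j}$. Therefore $\E|\cY\cap\cZ|\le10ps/\log M+3M^{-0.2}$.

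\paragraph{Bounding $\cY\cap\cP$.} Fix the past and $g$. Let $X$ count the vertices of the now fixed set $\cP$ whose leaving edge lies in block $t$. Given only the past, $X$ is a sum of independent indicators, each of mean at most $1/\Delta$. By Fact~\ref{fact:jensen},
\[
\frac{2|\cP|}\Delta\le\E[X\mid\text{past},\cE]\le\frac{(e-1)|\cP|}\Delta+\ln\frac1{\Pr[g\mid\text{past}]}.
\]
The last term has expectation at most $ps$, since $g$ takes at most $2^{ps}$ values. Hence $\E|\cP|\le4Tps$.

Now fix a good board, a block $t_2<t$, and the transcript before $(r,t_2)$. These determine $\cP$ and at most $K$ heads of exposed edges. By Lemma~\ref{lem:expose}$(i)$, a given head leads into $\cP$ along $j$ edges exposed at $(r,t_2)$ with probability at most $6^j|\cP|\cdot2T/M$. Summing over heads, $j<\beta$, and $t_2$ gives $\E|\cY\cap\cP|=O(T^3Kps/M)\le M^{-0.9}$.

Multiply~\eqref{eq:relay} by $\Delta/T$ and sum over the $pT$ times to finish the proof.
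\end{proof}

Call an exposed $a$-edge path \emph{regular} if it has one valley and no $\beta$ consecutive edges of it lie in one block.

\begin{lemma}\label{lem:one}
There is an absolute constant $C$ such that the expected number of regular paths, counted on good boards, is at most $(Cp/\ell)^\ell\,(s/\log M+M^{-1/10})$.
\end{lemma}

\begin{proof}
We first find a relay close to the valley of each regular path. Consider a slope with at least $4\beta p$ edges. One exists, since $a\ge9\beta p$ when $C_1$ is large. Among its first $4\beta p$ edges, some $4\beta$ consecutive ones are exposed in the same pass $r$. Their blocks weakly increase, so they form groups of fewer than $\beta$ edges according to block. The vertex $y$ between the second and third groups is a relay at $(r,t)$, where $t$ is the block of the third group. At least two more edges after the third group are exposed in pass $r$.

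If both slopes yield such a relay, choose the one with the earlier time $\zeta=(r,t)$. The edges of the path exposed by time $\zeta$ form a subpath through $y$, which we call the \emph{core}. It has at most $4\beta p$ edges on each slope, and thus at most $9\beta p$ edges in all.

We now count the paths that can arise from a given relay. Fix a good board, the transcript through time $\zeta$, a relay $y$ at $\zeta$ with its direction, and the position of $y$ in the path. These determine the core. Say that $j+2$ edges remain on the slope of $y$. On the other slope, either no edges remain, and we set $j'=0$, or $j'+1$ edges remain. Then $h=j+j'$ satisfies $\ell-O(p)\le h\le\ell$.

Fix the exposure times of the remaining edges, and apply Lemma~\ref{lem:expose}$(i)$ at these times in order. Any specified edges are exposed at these times with probability at most $\prod6q(e)$. Now sum over the edges. On each slope, the board determines the block of the first remaining edge, and this edge contributes at most $6$. By goodness, each later edge contributes at most $12/T$.

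Finally, sum over the times. On the slope of $y$, the time of the first remaining edge is determined, and the second has at most $\Delta_t$ choices. On the other slope, the first remaining edge has at most $p$ choices. The other times form two weakly increasing sequences, with at most $(2pT)^j/j!$ and $(2pT)^{j'}/j'!$ choices. So the expected number of extensions is at most
\[
36p\cdot\frac{12\Delta_t}T\cdot\frac{(24p)^h}{j!\,j'!}\le432p\cdot\frac{\Delta_t}{T}\cdot\frac{(48p)^h}{h!}.
\]
Moreover,
\[
\frac{p^h}{h!}\le\Big(\frac\ell p\Big)^{\ell-h}\frac{p^\ell}{\ell!}\le e^{O(\ell)}\Big(\frac p\ell\Big)^\ell,
\]
because $\ell-h=O(p)$. Sum over the at most $\ell$ positions of $y$ and over all relays, using Lemma~\ref{lem:relay}. Factors polynomial in $p$ and $\ell$ are absorbed into $C^\ell$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:closing}}

We apply Lemma~\ref{lem:search} three times. Always $N_a\le\ell M$, so bad boards contribute at most $\ell M^{-4}$ to $\E[N_a]$. In the stream version, the blocks of the edges along any one of these $\ell M$ paths are independent and uniform.

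\paragraph{Part $(a)$.} Use the parameters of Section~\ref{sec:one}. For small $c_1$, we have $\sigma\le\sigma'\le M^{-0.9}$ and $\xi\le M^{-0.002}$. For $f\le1$, the exponent of $\xi$ is at least $1000$. So the maximum in Lemma~\ref{lem:search} is at most $M^{-1.8}$.

By~\eqref{eq:many}, paths with at least two valleys contribute at most $4\ell M^{-0.8}$ to $\E[N_a]$. Paths with $\beta$ consecutive edges in one block contribute at most $\ell^2MT^{-200}\le\ell^2/M$. Together with Lemma~\ref{lem:one}, this gives
\[
\eta\le\Big(\frac{3Cp}\ell\Big)^\ell\Big(\frac s{\log M}+M^{-1/10}\Big)+2^{7\ell}M^{-0.7}.
\]
The claim follows for $C_1\ge3C$ and small $c_1$.

\paragraph{Part $(b)$.} Set $T=\lceil M^{\delta/30}\rceil$, $v=\lceil8/\delta\rceil$, and $a=\lfloor\ell/(4v)\rfloor$. The hypotheses imply $C_2p\le\ell\le c_2\log M$. For small $c_2$, we get $\sigma\le\sigma'\le M^{-\delta/2}$ and $\xi\le M^{-\delta/160}$. If $f\ge v$, then $\sigma^f\le M^{-4}$. If $f<v$, the exponent of $\xi$ is at least $\ell/8$. So for large $C_2$, the maximum in Lemma~\ref{lem:search} is at most $M^{-4}$.

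By~\eqref{eq:many}, paths with at least $v$ valleys contribute at most $4\ell M^{-3}$. Every other exposed path contains $j=\lceil a/(2v)\rceil\ge\ell/(10v^2)$ consecutive edges with monotone exposure times. The blocks of $j$ given consecutive edges allow this with probability at most
\[
2T^{-j}\binom{pT+j-1}{j}\le2\Big(\frac{2ep}j\Big)^j\le2M^{-4},
\]
where the last step uses the hypothesis and $C_2\ge60v^2$. Thus $\E[N_a]\le M^{-2}$. For small $c_2$, it follows that $\eta\le M^{-1/2}$.

\paragraph{Part $(c)$.} Here $T=1$, $\kappa=0$, and $\sigma\le M^{-\delta/2}$. Set $v=\lceil8/\delta\rceil$ and $a=4pv$, and recall that $\ell=16pv^2$. For $f<v$, the exponent of $\xi=\sigma^{1/4}$ is at least $4v$. So the maximum in Lemma~\ref{lem:search} is at most $\sigma^v\le M^{-4}$.

Adjacent layers have opposite parity, and odd layers speak first. Hence a monotone stretch of an exposed path has at most two edges in each pass. Each valley together with its slopes therefore has at most $4p$ edges, and every exposed $a$-edge path has at least $v$ valleys. There are $p^a$ vectors $\tau$ for each starting layer. Lemma~\ref{lem:valley} gives $\E[N_a]\le2\ell(12p)^aM^{-3}$. Since $p\log(2p)\le c_2\log M$, we conclude that $\eta\le M^{-3/2}$ for small $c_2$. \qed

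\section{Implications to Random Order Streaming Algorithms}

\subsection{Connected Components, Matchings, and Independent Sets}

For estimation problems, we can leave a few long cycles in the graph. This avoids both Lemma~\ref{lem:noise} and the factor $1+\ln m$ in Lemma~\ref{lem:hybrid}. The next theorem formalizes Result~\ref{res:cc}.

\begin{theorem}\label{thm:cc}
There is a constant $c>0$ such that the following holds for $p\le c\log n$ and $n^{-1/2}\le\eps\le c/p$. Suppose a $p$-pass algorithm in random order streams estimates the number of connected components to within $\eps n$, with probability at least $2/3$, on all $n$-vertex graphs of maximum degree two. Then its space is at least
\[
\min\Big\{\Big(\frac c{\eps p}\Big)^{c/\eps}\log n,\ \ n^c\Big\}.
\]
The same holds for the size of a maximum matching and of a maximum independent set.
\end{theorem}

\begin{proof}
Choose an odd $k$ between $1/(30\eps)$ and $1/(20\eps)$, and put $m=\lfloor n/k\rfloor\ge19\eps n$. Pad $G(\gamma)$ to $n$ vertices with isolated vertices. Take $\rho$ to be the identity and $R$ a random set of size $\lceil m/2\rceil$.

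The graph $G(\gamma_R)$ has at least $\lfloor m/2\rfloor$ cycles of odd length $k$. A uniform permutation has at most $1+\ln m$ cycles in expectation. So $G(\gamma)$ has at most $m/10$ cycles with probability $1-o(1)$.

In a union of cycles, the maximum matching and the maximum independent set both have size equal to half of the number of vertices minus half of the number of odd cycles. Each of the three parameters therefore differs by at least $0.19m>2\eps n$ between the two cases. Comparing the estimate with a threshold distinguishes the cases with advantage $1/3-o(1)$.

Suppose the space $s$ is at most $n^c$, and set $\ell=\min\{k-1,\lfloor(c_1/2)\log m\rfloor\}$. The second bound of Lemma~\ref{lem:hybrid} and Lemma~\ref{lem:closing}$(a)$ give
\[
s=\Omega\Big(\Big(\frac{\ell}{C_1p}\Big)^\ell\log m\Big).
\]
If $\ell=k-1$, this proves the theorem, as $m\ge\sqrt n$. Otherwise the right side exceeds $n$ for small $c$, which is a contradiction.
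\end{proof}

Combining Theorem~\ref{thm:cc} with the algorithm of~\cite{CKKP22}, the one-pass space complexity of estimating connected components is $(1/\eps)^{\Theta(1/\eps)}\log n$ bits. This holds for all sufficiently small $\eps$ for which that quantity is below a fixed power of $n$.

\subsection{Tightness for Gap Cycle Counting}

For completeness, we analyze the path-following algorithm of~\cite{PS18,CKKP22} with several passes.

\begin{proposition}\label{prop:upper}
For $1\le p\le k$, the problem $\GCC_{n,k}$ can be solved in $p$ passes over a random order stream with $O(k/p)^k\log n$ bits.
\end{proposition}

\begin{proof}
From a given start vertex, grow a path along each of its two edges. Extend a path whenever its next edge arrives, storing only its start, its last edge, and its length. Answer ``$k$-cycles'' if some path closes after exactly $k$ edges. This never errs on $2k$-cycles.

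On a $k$-cycle, fix a direction and cut the cycle into $p$ segments of at most $\lceil k/p\rceil$ edges each. The path closes if every segment arrives in order. This has probability at least $\varphi=(\lceil k/p\rceil!)^{-p}$, independently for different cycles.

Any $k\lceil2/\varphi\rceil$ start vertices meet at least $2/\varphi$ cycles, so one of them succeeds with probability at least $1-e^{-2}$. If the graph has fewer vertices than this, store all of it. The space is $O(k\varphi^{-1}\log n)=O(k/p)^k\log n$.
\end{proof}

\end{document}
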